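# Selberg's eigenvalue conjecture for Picard modular surfaces of small discriminant

Claude

*Autonomous unpublished manuscript*

**Abstract.** For congruence quotients of the complex hyperbolic plane, Selberg's conjecture predicts that the Laplace operator has no eigenvalue between $0$ and $4$, the bottom of the continuous spectrum. We prove this for the Picard modular groups of all 83 imaginary quadratic fields of discriminant $-D$ with $D\le 266$, and for a number of congruence subgroups. For $D\le 11$ we also prove the corresponding conjecture for differential forms. Both results use a theorem on $\mathrm{GL}_n$, valid for every $n$: over these fields, a cuspidal representation of small level with real spherical parameters at infinity becomes a sum of trivial characters after solvable base change.

## 1. Introduction

Let $K$ be an imaginary quadratic field with discriminant $-D$ and ring of integers $\mathcal O$. The Picard modular group $\Gamma=\mathrm U(2,1;\mathcal O)$ acts on the complex hyperbolic plane $\mathbb B$, which we normalize to have sectional curvature in $[-4,-1]$. On the quotient by any congruence subgroup, the Laplace operator has continuous spectrum $[4,\infty)$. The analogue of Selberg's conjecture states that there is no eigenvalue in $(0,4)$. For differential forms it states that there is none in $(0,1)$. See Bergeron and Clozel [BC].

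Li [Li] proved $\lambda_1\ge 3$ for functions. Bergeron and Clozel [BC, Théorème 1], following Harris and Li [HL], used base change to obtain $84/25$ for functions and $9/25$ for one-forms. With the exponent $5/14$ of Kim–Sarnak and Blomer–Brumley [BB], their argument gives $171/49$ and $24/49$. Lauret [La] studied the question numerically. We know of no Picard modular group for which the conjectured bounds had been proved. By contrast, the conjecture for $\mathrm{SL}_2(\mathbb Z)$ has been verified in many levels with the trace formula [BS], [BLS].

Our tool is the discriminant inequality of Stark, Odlyzko, Serre and Poitou [Od], [Po]. Mestre [Me] carried it over to other $L$-functions, and Miller [Mi] used it to bound Laplace eigenvalues for $\mathrm{SL}_n(\mathbb Z)$. Chenevier and Lannes [CL] and Chenevier [Ch] applied it to Rankin–Selberg products of several algebraic representations at once. The inequality in §3 is of their kind, with the observation that real non-tempered parameters only strengthen it.

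In §4 we pass to the top of a tower of class fields, as is done for unramified extensions in [Ya]. There the known functorial lifts turn a single non-trivial representation into more representations than the inequality allows. The use of such lifts in positivity arguments goes back to [HR].

The conjecture is not proved here for all congruence groups. The method reaches finitely many of them, and it cannot pass the limit $(4\pi e^\gamma)^2\approx 500.9$ for the quantity $\Delta$ defined below.

### 1.1. Overview of the main results

For a non-zero ideal $\mathfrak n\subset\mathcal O$, put $\Delta=D\cdot\mathrm N\mathfrak n$ and let $h$ be the ray class number modulo $\mathfrak n$. We call the pair $(K,\mathfrak n)$ *small* if
$$\Delta<B(19h),$$
where $B$ is the increasing function defined in (3.2). By Lemma A.1, it is sufficient that
$$\log\Delta\le 6.216-8.65\,(19h)^{-2/3}.$$
It is also sufficient that $h$ and $\Delta$ fit one column of the following table.

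| $h\ge$ | 1 | 2 | 3 | 4 | 5 | 6 | 8 | 10 |
|---|---|---|---|---|---|---|---|---|
| $\Delta\le$ | 163 | 235 | 279 | 309 | 330 | 346 | 369 | 385 |

Among the fields with $D\le266$, those of class number one have $D\le163$, and those of class number two have $D\le235$. Hence $(K,\mathcal O)$ is small for every $D\le266$.

*Functions.* Let $N\ge1$ be divisible only by primes that split in $K$, and let $\Gamma(N)\subset\Gamma$ be the principal congruence subgroup.

**Theorem A.** *Suppose that $(K,N\mathcal O)$ is small. This holds in particular if $N=1$ and $D\le 266$.*

i) *The Laplace operator in $L^2(\Gamma(N)\backslash\mathbb B)$ has no eigenvalue in $(0,4)$.*

ii) *If $h=1$, then $4$ is not an eigenvalue either.*

Examples with $N>1$ are $(D,N)=(3,7)$, $(4,5)$, $(7,4)$, $(8,3)$ and $(11,5)$. In the first of these, $\Gamma(7)$ has index $5\,630\,688$ in $\mathrm{SU}(2,1;\mathcal O)$.

Part i) also holds for $\mathrm{SU}(2,1;\mathcal O)$ with $D\le 266$. This group has the same image in $\mathrm{PU}(2,1)$ as $\Gamma$ unless $D=3$, and in that case it contains $\Gamma(7)$. The bound is sharp, since $4$ is an eigenvalue for $D=23$; see §5.2.

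*Differential forms.* Here the range is shorter. It includes the Eisenstein and Gauss integers.

**Theorem B.** *Let $D\in\{3,4,7,8,11\}$. In every degree, the Hodge Laplacian on square integrable differential forms on $\Gamma\backslash\mathbb B$ has no eigenvalue in $(0,1)$.*

*General linear groups.* All cuspidal representations in this paper are unitary. A representation over a totally imaginary field has *real type* if each of its archimedean Langlands parameters is a sum of characters $z\mapsto|z|^{2a}$ with $a\in\mathbb R$. The notion of *level* $\mathfrak n$ is defined in §2. It covers every representation with a vector fixed by the principal congruence subgroup modulo $\mathfrak n$.

**Theorem C.** *Let $(K,\mathfrak n)$ be small. There is a solvable Galois extension $L/K$, unramified outside $\mathfrak n$ and of degree less than $19h$, with the following property. For every $n\ge1$ and every cuspidal representation $\pi$ of $\mathrm{GL}_n(\mathbb A_K)$ of real type and level $\mathfrak n$, the base change of $\pi$ to $L$ is $1\boxplus\cdots\boxplus1$. In particular:*

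i) *All archimedean exponents $a$ of $\pi$ are zero.*

ii) *The Satake parameters of $\pi$ at primes not dividing $\mathfrak n$ are roots of unity.*

iii) *If $h=1$, then $\pi$ is the trivial character.*

Part ii) proves, in this range, the expected algebraicity of the Hecke eigenvalues of forms of Galois type at infinity. It applies in particular to the Picard Maass forms with eigenvalue $4$.

Theorem C is proved in §4, and Theorems A and B in §5. The appendix contains the numerical estimates, all of which can be checked by hand.

## 2. Levels and conductors

We need a bound on ramification that is preserved by tensor products and by base change. We formulate it for Langlands parameters, using the local correspondence [HT].

Let $\mathfrak p$ be a prime of $K$ and let $e\ge0$ be its exponent in $\mathfrak n$. Denote by $R_{\mathfrak p}$ the closure of the union of the upper ramification groups $G^u_{K_\mathfrak p}$ with $u>e-1$. This is a normal subgroup of the Weil group of $K_\mathfrak p$. For $e=0$ it is the inertia group.

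A finite Galois extension $L/K$ is *admissible* if all the groups $R_\mathfrak p$ act trivially on it. Composita of admissible extensions are admissible. The largest abelian admissible extension is the ray class field modulo $\mathfrak n$, which has degree $h$.

Let $L$ be admissible. An automorphic representation of $\mathrm{GL}_n(\mathbb A_L)$ has *level* $\mathfrak n$ if two conditions hold at each prime $\mathfrak P\mid\mathfrak p$:

- its Weil–Deligne parameter is trivial on $R_\mathfrak p$;
- its monodromy operator vanishes if $\mathfrak p\nmid\mathfrak n$.

These conditions pass to duals, tensor products and direct summands of parameters, and to restrictions to larger admissible fields. The same is true for real type.

The local correspondence for $\mathrm{GL}_n$ preserves depth [ABPS]. If $e\ge1$, a representation of $\mathrm{GL}_n(K_\mathfrak p)$ with a vector fixed by $1+\mathfrak p^eM_n(\mathcal O_\mathfrak p)$ has depth at most $e-1$. Its parameter is therefore trivial on $R_\mathfrak p$.

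**Lemma 2.1.** *Let $L$ be admissible, of degree $\ell$ over $K$. Let $\pi$ and $\pi'$ be cuspidal of level $\mathfrak n$ on $\mathrm{GL}_n(\mathbb A_L)$ and $\mathrm{GL}_{n'}(\mathbb A_L)$, and let $\mathfrak f$ be the conductor of $\pi\times\pi'$. Then*
$$|d_L|^{nn'}\,\mathrm N\mathfrak f\le\Delta^{nn'\ell}.$$

*Proof.* Fix $\mathfrak p$. Induce the tensor product of the two parameters from each $L_\mathfrak P$ to $K_\mathfrak p$, and take the direct sum. The result has dimension $nn'\ell$. It is trivial on $R_\mathfrak p$, because $R_\mathfrak p$ is normal.

If $e=0$, this representation is unramified. If $e\ge1$, its slopes are at most $e-1$, so its conductor exponent is at most $nn'\ell+(e-1)nn'\ell$.

By the induction formula for conductors, $\mathfrak d_{L/K}^{nn'}\,\mathrm N_{L/K}\mathfrak f$ therefore divides $\mathfrak n^{nn'\ell}$. Take norms and use $|d_L|=D^\ell\,\mathrm N\mathfrak d_{L/K}$. ∎

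## 3. The discriminant inequality

We show that a large supply of representations of level $\mathfrak n$ forces $\Delta$ to be large.

*Test functions.* We use Tartar's function [Po]. For $y>0$ put
$$f_y(x)=\Bigl(\frac{3(\sin u-u\cos u)}{u^3}\Bigr)^2,\qquad u=x\sqrt y .$$
The expression in parentheses is the Fourier transform of the probability density $\frac34(1-t^2)$ on $[-1,1]$. Thus $f_y$ is even and positive definite, with $0\le f_y\le f_y(0)=1$. Parseval's formula gives
$$\int_0^\infty f_y(x)\,dx=\frac{3\pi}{5\sqrt y}.\tag{3.1}$$
With Euler's constant $\gamma$, define
$$I(y)=\int_0^\infty\frac{1-f_y(x)}{\sinh x}\,dx,\qquad
\log B(d)=2(\gamma+\log4\pi)-\inf_{y>0}\Bigl(2I(y)+\frac{12\pi}{5d\sqrt y}\Bigr).\tag{3.2}$$

*Rankin–Selberg products.* Let $L$ be admissible of degree $\ell$ over $K$, so that $L$ has $\ell$ complex places. Let $\pi_1,\dots,\pi_r$ be pairwise non-isomorphic cuspidal representations of level $\mathfrak n$ of the groups $\mathrm{GL}_{n_i}(\mathbb A_L)$. Assume that their archimedean parameters are sums of characters
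$$(z/|z|)^k\,|z|^{2a},\qquad k\in\mathbb Z,\quad a\in\mathbb R.$$
Such a character has $L$-factor $\Gamma_{\mathbb C}(s+a+|k|/2)$, where $\Gamma_\mathbb C(s)=2(2\pi)^{-s}\Gamma(s)$.

Put $m=\sum_i n_i^2$, and form the product of completed $L$-functions
$$\Lambda(s)=\prod_{i,j}\Lambda(s,\pi_i\times\tilde\pi_j)^{n_in_j}=q^{s/2}\prod_b\Gamma_\mathbb C(s+b)\cdot Z(s).$$
Here $Z$ is the Euler product over the finite places, and $b$ runs over a multiset of $m^2\ell$ real numbers. Lemma 2.1 gives $q\le\Delta^{m^2\ell}$.

We use the following standard facts; see [Co].

- Each shift satisfies $b>-1$.
- The function $\Lambda$ is meromorphic of order one and satisfies $\Lambda(1-s)=\pm\Lambda(s)$. Its zeros lie in $0\le\operatorname{Re}s\le1$.
- The factor with index $(i,j)$ is entire unless $\pi_j\cong\pi_i\otimes|\det|^{it}$ for some real $t$. Since the exponents $a$ are real, this forces $t=0$ and $i=j$. So the only poles of $\Lambda$ are at $0$ and $1$, each of order $m$.

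Moreover, $Z$ is the Rankin–Selberg function of a unitary isobaric representation with its dual. By [HR, Lemma a],
$$-\frac{Z'}{Z}(s)=\sum_{n\ge 2} c(n)\,n^{-s}\qquad\text{with }c(n)\ge0 .$$

**Proposition 3.1.** *Suppose that $w\ge0$ is a measurable function such that*
$$\frac1{m^2\ell}\sum_be^{-bx}\ge1-w(x)\qquad(x>0).$$
*Then*
$$\log\Delta\ge\log B(m\ell)-2\int_0^\infty\frac{w(x)}{\sinh x}\,dx .$$
*If all the $\pi_i$ have real type, then $\Delta\ge B(m\ell)$.*

*Proof.* Let $f$ be smooth, even, compactly supported, non-negative and positive definite, with $f(0)=1$. Put
$$F(x)=\frac{f(x)}{\cosh(x/2)},\qquad\Phi(s)=\int_\mathbb R F(x)\,e^{(s-1/2)x}\,dx .$$
The function $\Phi$ is entire, decays rapidly in vertical strips, and satisfies $\Phi(1-s)=\Phi(s)$. On the two boundary lines of the critical strip, its real part equals $\int f(x)\cos(tx)\,dx\ge0$, where $t=\operatorname{Im}s$. By the minimum principle, $\operatorname{Re}\Phi\ge0$ in the whole strip. We also have $\Phi(0)+\Phi(1)=4\int_0^\infty f$.

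Integrate $\Phi\,\Lambda'/\Lambda$ around the strip $-1\le\operatorname{Re}s\le2$ and apply the functional equation. With $\rho$ running over the zeros of $\Lambda$, this gives
$$\sum_\rho\Phi(\rho)=4m\int_0^\infty f+\frac1{\pi i}\int_{\operatorname{Re}s=2}\frac{\Lambda'}{\Lambda}(s)\,\Phi(s)\,ds.\tag{3.3}$$
We evaluate the last integral on the line $\operatorname{Re}s=2$ itself, so that negative shifts $b$ cause no difficulty. We use Fourier inversion and Gauss's formula:
$$\frac1{2\pi i}\int_{\operatorname{Re}s=2}\Phi(s)e^{-sx}\,ds=F(x)e^{-x/2},\qquad
\frac{\Gamma'}{\Gamma}(z)=\int_0^\infty\Bigl(\frac{e^{-x}}x-\frac{e^{-zx}}{1-e^{-x}}\Bigr)dx .$$
The conductor contributes $\log q$. The finite places contribute
$$-2\sum_n c(n)\,n^{-1/2}F(\log n)\le0 .$$
Since $\int_0^\infty(e^{-x}/x-1/\sinh x)\,dx=-\gamma-\log2$, the factor $\Gamma_\mathbb C(s+b)$ contributes
$$-2\log2\pi+2\int_0^\infty\Bigl(\frac{e^{-x}}x-\frac{f(x)e^{-bx}}{\sinh x}\Bigr)dx
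=-2(\gamma+\log4\pi)+2\int_0^\infty\frac{1-f(x)e^{-bx}}{\sinh x}\,dx .$$
As $0\le f\le1$, the average of $1-f(x)e^{-bx}$ over $b$ is at most $1-f(x)+w(x)$.

The real part of the left side of (3.3) is non-negative. Dividing by $m^2\ell$, we obtain
$$\log\Delta\ge2(\gamma+\log4\pi)-2\int_0^\infty\frac{1-f(x)+w(x)}{\sinh x}\,dx-\frac4{m\ell}\int_0^\infty f .$$
Apply this to $f(x)=f_y(x)g(x/T)$, where $g$ is a fixed function with the properties required of $f$, and let $T\to\infty$. Dominated convergence and (3.1) give the first assertion.

Suppose that all the $\pi_i$ have real type. Then the shifts are differences of exponents, and exchanging $i$ and $j$ shows that their multiset is invariant under $b\mapsto-b$. The average of $e^{-bx}$ equals the average of $\cosh bx$, which is at least $1$. So we may take $w=0$. ∎

## 4. Representations of real type

In this section we prove Theorem C. We use the following cases of functoriality. In each of them, the lift of a cuspidal representation is an isobaric sum of unitary cuspidal representations, and it has the expected parameter at every place.

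- Base change along solvable Galois extensions exists [AC, Chapter 3].
- For $\sigma$ on $\mathrm{GL}_2$, the lift $\operatorname{Ad}\sigma$ exists. It is cuspidal unless $\sigma$ has a non-trivial self-twist [GJ].
- The lift $\operatorname{Sym}^3\sigma$ exists. It is cuspidal unless $\sigma$ or $\operatorname{Ad}\sigma$ has a non-trivial self-twist [KS].
- The lift $\operatorname{Sym}^4\sigma$ exists, and so does $\wedge^2\Pi$ for $\Pi$ on $\mathrm{GL}_4$ [Ki], [He].

We also use that a self-dual cuspidal representation of $\mathrm{GL}_3$ with trivial central character has the form $\operatorname{Ad}\sigma$ [Ra].

*The field $L$.* Let $(K,\mathfrak n)$ be small. Applying Proposition 3.1 to the trivial character shows that every admissible extension has degree less than $19h$. Hence there is a largest solvable admissible extension $L$. Its degree $\ell$ is at least $h$. If $h=1$, then $L/K$ has no non-trivial abelian subextension, so $L=K$.

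Let $\mathcal S$ be the set of all cuspidal representations of real type and level $\mathfrak n$ of the groups $\mathrm{GL}_n(\mathbb A_L)$ with $n\ge1$. We call $n$ the rank of such a representation. For any finite subset of $\mathcal S$, Proposition 3.1 gives $m\ell<19h\le19\ell$. Therefore
$$\sum_{\Pi\in\mathcal S}(\operatorname{rank}\Pi)^2\le18.\tag{4.1}$$

**Lemma 4.1.** *The only character in $\mathcal S$ is the trivial one. Every element of $\mathcal S$ has trivial central character and has no non-trivial self-twist.*

*Proof.* A unitary character $\chi$ of real type is trivial at infinity, so it has finite order. Suppose that it has level $\mathfrak n$. Then all conjugates of all the $R_\mathfrak p$ fix the cyclic extension of $L$ cut out by $\chi$. The Galois closure of this extension over $K$ is thus solvable and admissible, so it equals $L$. Hence $\chi=1$.

The central character of any $\Pi\in\mathcal S$ lies in $\mathcal S$, so it is trivial.

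Suppose that $\Pi\otimes\chi\cong\Pi$. Then $\chi$ has finite order and is trivial at the complex places. At a finite place, $\chi$ is trivial on every subgroup on which the parameter of $\Pi$ is trivial. So $\chi\in\mathcal S$, and $\chi=1$. ∎

**Proposition 4.2.** *The set $\mathcal S$ consists of the trivial character alone.*

*Proof.* Let $\Pi\in\mathcal S$ have rank $n\ge2$. By (4.1) we have $n\le4$. Below, $L^S$ denotes a partial $L$-function, with $S$ containing the archimedean and the ramified places. Recall that $L^S(s,\Pi)$ is holomorphic and non-zero at $s=1$, and that $L^S(s,\Pi\times\Pi)$ has at most a simple pole there.

*Rank two.* By Lemma 4.1, $\operatorname{Ad}\Pi$ is cuspidal, and it lies in $\mathcal S$. By the same lemma, $\operatorname{Sym}^3\Pi$ is cuspidal, and it too lies in $\mathcal S$. The sum in (4.1) is then at least $1+4+9+16$, a contradiction. So $\mathcal S$ has no element of rank two.

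*Rank three.* Since $1+9+9>18$, we must have $\mathcal S=\{1,\Pi\}$. The dual of $\Pi$ lies in $\mathcal S$, so $\Pi$ is self-dual. Hence $\Pi=\operatorname{Ad}\sigma$ for a cuspidal $\sigma$, which need not belong to $\mathcal S$.

Put $\Sigma=\operatorname{Sym}^4\sigma\otimes\omega_\sigma^{-2}$, where $\omega_\sigma$ is the central character of $\sigma$. At each place the parameters satisfy
$$\phi_\Pi\otimes\phi_\Pi=1\oplus\phi_\Pi\oplus\phi_\Sigma .$$
So the cuspidal constituents of $\Sigma$ lie in $\mathcal S$. As $\Sigma$ has rank five, the trivial character occurs in it at least twice. Then
$$L^S(s,\Pi\times\Pi)=\zeta_L^S(s)\,L^S(s,\Pi)\,L^S(s,\Sigma)$$
has a pole of order at least three at $s=1$, a contradiction.

*Rank four.* Again $\mathcal S=\{1,\Pi\}$. The lift $\wedge^2\Pi$ has rank six, and its constituents lie in $\mathcal S$. So it contains the trivial character at least twice, and $L^S(s,\wedge^2\Pi)$ has at least a double pole at $s=1$. But
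$$L^S(s,\Pi\times\Pi)=L^S(s,\wedge^2\Pi)\,L^S(s,\Pi,\operatorname{Sym}^2),$$
and the last factor does not vanish at $s=1$ by [Sh]. This is a contradiction. ∎

*Proof of Theorem C.* The cuspidal constituents of the base change of $\pi$ to $L$ lie in $\mathcal S$, so they are trivial.

Base change does not alter the parameter at a complex place, which gives i). At a prime $\mathfrak p\nmid\mathfrak n$, it raises the Satake parameters to the power given by the residue degree, which gives ii). Part iii) holds because $L=K$ when $h=1$. ∎

## 5. Picard modular surfaces

We now attach representations of $\mathrm{GL}_3(\mathbb A_K)$ to small eigenvalues, keeping track of their level.

### 5.1. Base change

Let $G$ be the unitary group over $\mathbb Q$ of the hermitian form $x_1\bar x_3+x_2\bar x_2+x_3\bar x_1$ on $K^3$. Its Gram matrix is equivalent over $\mathbb Z$ to $\operatorname{diag}(1,1,-1)$. Let $U_p\subset G(\mathbb Q_p)$ be the stabilizer of $(\mathcal O\otimes\mathbb Z_p)^3$, and let $U(N)\subset\prod_pU_p$ be the kernel of reduction modulo $N$. Then $\Gamma(N)=G(\mathbb Q)\cap U(N)$.

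*Principal series.* For $k\in\mathbb Z$ and $\nu\in\mathbb C$, let $I(k,\nu)$ be the representation of $G(\mathbb R)$ obtained by normalized induction from the character
$$\operatorname{diag}(z,u,\bar z^{-1})\mapsto|z|^\nu\,(z/|z|)^k\,u^{-k}.$$
These are the principal series with trivial central character. The infinitesimal character of $I(k,\nu)$ is
$$\Bigl(\frac{k+\nu}2,\;-k,\;\frac{k-\nu}2\Bigr),\tag{5.1}$$
and its Casimir eigenvalue corresponds to the Laplace eigenvalue
$$\lambda=4-3k^2-\nu^2.\tag{5.2}$$
If $\nu\notin k+2\mathbb Z$, or if $(k,\nu)=(0,0)$, then $I(k,\nu)$ is irreducible and isomorphic to $I(k,-\nu)$. For these facts see [BM, §§9–10], where the parameter $j$ equals $3k$.

*The discrete spectrum.* Rogawski [Ro, Chapters 12 and 13] attaches to each discrete automorphic representation $\pi$ of $G$ an isobaric representation $\Pi$ of $\mathrm{GL}_3(\mathbb A_K)$; see also [BC, Chapter 8]. One of the following cases holds.

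a) $\Pi$ is a sum of pairwise distinct unitary cuspidal representations. At every place it is the base change of the $L$-packet containing the local component of $\pi$.

b) $\pi$ is one-dimensional, or it lies in an Arthur packet with $\Pi=\mu|\cdot|^{1/2}\boxplus\mu|\cdot|^{-1/2}\boxplus\chi$. In both situations the infinitesimal character of $\pi_\infty$ consists of three integers, two of which differ by $1$.

**Proposition 5.1.** *Let $\pi$ be a discrete automorphic representation of $G$ with a non-zero $U(N)$-fixed vector. Suppose that $\pi_\infty=I(k,\nu)$, where either $k=0$ and $0\le\nu<2$, or $k=\pm1$ and $0<\nu<1$. Then $\Pi$ is as in* a), *it has level $N\mathcal O$, and its archimedean parameter is*
$$(z/|z|)^k|z|^\nu\;\oplus\;(z/|z|)^{-2k}\;\oplus\;(z/|z|)^k|z|^{-\nu}.\tag{5.3}$$

*Proof.* In the given ranges, (5.1) is integral only for $(k,\nu)=(0,0)$, and then its entries are equal. This excludes case b). The base change of $I(k,\nu)$ has parameter (5.3). It remains to check the level at each prime $p$.

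*Split primes.* We have $G(\mathbb Q_p)=\mathrm{GL}_3(\mathbb Q_p)$, and the two components of $\Pi$ above $p$ are $\pi_p$ and its dual. Both have vectors fixed by the principal congruence subgroup modulo $N$. The level condition follows from §2.

*Inert primes.* Here $p\nmid N$ and $U_p$ is hyperspecial. So $\Pi$ is unramified above $p$.

*Ramified primes.* Again $p\nmid N$. The group $U_p$ contains the maximal compact subgroup of the diagonal torus and the antidiagonal Weyl element. It also contains every upper unipotent element whose corner entry $y$ is integral, since the adjacent entry $x$ satisfies $x\bar x=-y-\bar y$. These elements generate the stabilizer of a special vertex of the tree, also when $p=2$ [Ti, 1.15 and 3.11]. Thus $U_p$ is a special maximal compact subgroup.

Consequently $\pi_p$ is a constituent of a principal series induced from an unramified character $\chi$ of $K_\mathfrak p^\times$. The $U_p$-fixed vectors in that principal series form a line [Ca].

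By [Ro, §12.2], such a principal series can have a square integrable constituent in only two cases. The first is $\chi=|\cdot|_\mathfrak p^{\pm1}$. There the fixed line belongs to the trivial representation, so the Steinberg constituent has no fixed vector. The second is $\chi=\eta|\cdot|_\mathfrak p^{\pm1/2}$, where $\eta$ restricts to the quadratic character of $K_\mathfrak p/\mathbb Q_p$. This cannot occur, because that quadratic character is ramified.

Hence $\pi_p$ is not square integrable. Its base change has the parameter $\chi\oplus1\oplus\chi^{-1}$ with zero monodromy, which is unramified. ∎

### 5.2. Functions

*Proof of Theorem A.* Take an $L^2$-eigenfunction with eigenvalue $\lambda\in(0,4]$, and write $\lambda=4-\nu^2$ with $0\le\nu<2$. The surface $\Gamma(N)\backslash\mathbb B$ is a connected component of
$$G(\mathbb Q)\backslash\bigl(\mathbb B\times G(\mathbb A_f)/U(N)\bigr).$$
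Extend the eigenfunction by zero to the other components. It lies in the discrete spectrum, so it yields a discrete representation $\pi$ with a $U(N)$-fixed vector and with $\pi_\infty=I(0,\nu)$.

By Proposition 5.1, the cuspidal constituents of $\Pi$ have real type and level $N\mathcal O$. Theorem C i) gives $\nu=0$, which proves i).

If $h=1$, then Theorem C iii) gives $\Pi=1\boxplus1\boxplus1$. This is impossible, since the constituents in case a) are distinct. That proves ii). ∎

*Remark.* Let $D=23$, and let $\chi$ be a class group character of order three. The sum $1\boxplus\chi\boxplus\chi^2$ defines a discrete endoscopic packet of $G$. The character $\chi$ is trivial at every non-split place. So each local packet consists of a single irreducible spherical principal series, which at infinity is $I(0,0)$. By Rogawski's multiplicity formula [Ro, §13.3], the resulting representation occurs in the discrete spectrum. Hence $4$ is an eigenvalue on the adelic quotient of level one. The center of $G(\mathbb A_f)$ acts trivially on this representation, and twisting by the three characters of $\det$ that detect the connected components preserves it. The eigenfunction is therefore supported on a single component. Its unramified Whittaker function does not vanish at the identity, so this component is $\Gamma\backslash\mathbb B$.

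### 5.3. Differential forms

*Proof of Theorem B.* Suppose that an $L^2$-eigenform has eigenvalue $\lambda\in(0,1)$. By Kuga's lemma, it yields a discrete representation $\pi$ with a $U(1)$-fixed vector. The component $\pi_\infty$ has trivial central character and the corresponding Casimir eigenvalue. It also shares a type of the maximal compact subgroup with the exterior algebra of the complexified tangent space.

By the subquotient theorem, $\pi_\infty$ is a constituent of some $I(k,\nu)$. The element $\operatorname{diag}(\zeta,\zeta^{-2},\zeta)$ acts on the complexified tangent space with eigenvalues $1,1,\zeta^3,\zeta^{-3}$. So on the exterior algebra only the eigenvalues $1$ and $\zeta^{\pm3}$ occur. Frobenius reciprocity gives $k\in\{0,\pm1\}$.

By (5.2), we may assume that either $k=0$ and $\sqrt3<\nu<2$, or $k=\pm1$ and $0<\nu<1$. In both cases $I(k,\nu)$ is irreducible, so $\pi_\infty=I(k,\nu)$. The first case is excluded as in the proof of Theorem A. In the second case we apply Proposition 5.1 and distinguish two possibilities.

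*$\Pi$ is not cuspidal.* The first and third characters in (5.3) are not unitary. So they make up the parameter of a cuspidal constituent $\sigma$ of rank two. The lift $\operatorname{Ad}\sigma$ has level $\mathcal O$ and archimedean parameter $|z|^{2\nu}\oplus1\oplus|z|^{-2\nu}$. Theorem C, applied to its cuspidal constituents, gives $\nu=0$. This is a contradiction.

*$\Pi$ is cuspidal.* We apply Proposition 3.1 to $\Pi$ alone, with $L=K$ and $m=9$. The nine shifts of $\Pi\times\tilde\Pi$ are $0$ three times, $\pm\nu$ once each, and $\frac32\pm\frac\nu2$ twice each. So we may take $w(x)=\frac49(1-e^{-3x/2})$. We have
$$\int_0^\infty\frac{1-e^{-3x/2}}{\sinh x}\,dx=\frac{\Gamma'}{\Gamma}\Bigl(\frac54\Bigr)-\frac{\Gamma'}{\Gamma}\Bigl(\frac12\Bigr)=4-\frac\pi2-\log2<1.737 .$$
Together with Lemma A.1 i), this gives
$$\log D>6.216-8.65\cdot9^{-2/3}-\tfrac89\cdot1.737>2.67 .$$
Hence $D>14$, contrary to the hypothesis. ∎

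## Appendix A. Numerical estimates

We bound the function $B$ from below. Part ii) of the lemma gives the first two columns of the table in §1.1, and part i) gives the others.

**Lemma A.1.**

i) *For all $d>0$ we have $\log B(d)>6.216-8.65\,d^{-2/3}$.*

ii) *We have $B(19)>163$ and $B(38)>235$.*

*Proof.* We use that $2(\gamma+\log4\pi)>6.2164$. The convolution square of the density $\frac34(1-t^2)$ on $[-1,1]$ is
$$p(t)=\tfrac3{160}\bigl(32-40t^2+20|t|^3-|t|^5\bigr),\qquad|t|\le2 .$$
Its second, fourth and sixth moments are $\frac25$, $\frac{72}{175}$ and $\frac{64}{105}$.

We have $f_y(x)=\int\cos(tx\sqrt y)\,p(t)\,dt$ and $1/\sinh x=2\sum_{k\text{ odd}}e^{-kx}$. Therefore
$$I(y)=\sum_{k\ge1\text{ odd}}I_k(y),\qquad
I_k(y)=\frac2k\int_{-2}^2\frac{yt^2}{k^2+yt^2}\,p(t)\,dt\le\frac{4y}{5k^3}.\tag{A.1}$$

i) Summing (A.1) gives $2I(y)\le\frac75\zeta(3)\,y$. Minimizing over $y$, the infimum in (3.2) is at most
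$$3\Bigl(\frac{7\zeta(3)}5\Bigr)^{1/3}\Bigl(\frac{6\pi}{5d}\Bigr)^{2/3}<8.65\,d^{-2/3}.$$

ii) For $d=19$ take $y=\frac13$. Direct integration gives
$$I_1\bigl(\tfrac13\bigr)=\frac{211}{20}+\frac{621}{80}\log\frac73-\frac{57\sqrt3}5\arctan\frac2{\sqrt3}<0.20395 .$$
The inequality $v/(1+v)\le v-v^2+v^3$ for $v\ge0$ gives
$$I_3\bigl(\tfrac13\bigr)\le\frac23\Bigl(\frac2{5\cdot27}-\frac{72}{175\cdot27^2}+\frac{64}{105\cdot27^3}\Bigr)<0.00953 .$$
By (A.1), the remaining terms add up to at most
$$\frac4{15}\Bigl(\frac78\zeta(3)-\frac{28}{27}\Bigr)<0.00394 .$$
So $2I(\frac13)<0.435$. Since $12\pi\sqrt3/95<0.6874$, we obtain
$$\log B(19)>5.094>\log163=5.09375\ldots$$

For $d=38$ take $y=\frac16$. Jensen's inequality for the concave function $v/(1+v)$ gives $I_1(\frac16)\le\frac18$. By (A.1), the other terms add up to less than $0.007$. Since $12\pi\sqrt6/190<0.4861$, we obtain
$$\log B(38)>5.466>\log235=5.45958\ldots\qquad∎$$
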